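\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{fact}{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\UT}{\mathsf{T}}
\newcommand{\bydef}{\stackrel{\mathrm{def}}{=}}
\newcommand{\bY}{\bm{Y}}
\newcommand{\bW}{\bm{W}}
\newcommand{\bO}{\bm{O}}
\newcommand{\bD}{\bm{D}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bs}{\bm{\sigma}}
\newcommand{\bz}{\bm{\zeta}}
\newcommand{\ii}{\mathrm{i}}
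\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\seeapp}[1]{\begin{proof}See Appendix~\ref{#1}.\end{proof}}

\title{Sharp Detection Thresholds and Optimal Tests for\\
Spiked Matrix Models with Rotationally Invariant Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a rank-one signal can be detected in noise drawn from a rotationally invariant trace ensemble. The noise potential is any regular analytic function, the spectrum may consist of several intervals, and the signal prior is any centered sub-Gaussian law. Away from the phase boundary, the spiked and null laws are asymptotically singular if the signal creates an outlier or an explicit scalar function takes a positive value, and they are mutually contiguous otherwise. Throughout the contiguous phase, the likelihood ratio of the observation $\bY$ is asymptotically proportional to $\det\varphi(\bY)^{-1/2}$, for an explicit function $\varphi$ that does not depend on the prior. A linear spectral statistic is therefore optimal among all tests, and we compute its limiting error when the spectrum is an interval. We also show that detectability need not be monotone in the signal strength: for some noise ensembles, a spike can be detected reliably while a stronger one cannot be, by any test.
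\end{abstract}

\tableofcontents

\section{Introduction}

We study the detection of a random unit vector $\bu\in\R^N$ in the \emph{spiked matrix model}
\begin{equation}\label{eq:model}
\bY=\theta\,\bu\bu^\UT+\bW\in\R^{N\times N},
\end{equation}
where $\theta>0$ is the signal strength and $\bW$ is a symmetric noise matrix. Write $\PP_N$ for the law of \eqref{eq:model} and $\QQ_N$ for the law of $\bW$. Given one matrix, we ask whether these two laws can be told apart with vanishing error and, if they cannot, which test is best.

For Gaussian Wigner noise, both questions have been answered. An eigenvalue leaves the bulk exactly when $\theta>1$ \cite{BBP,FP}. Below this transition the eigenvalues do not allow reliable detection \cite{OMH,MRZ,JO}, although the full matrix may do so if the prior is sufficiently sparse \cite{PWBM,Banks}. El Alaoui, Krzakala and Jordan \cite{EKJ} identified the whole region of contiguity for bounded i.i.d.\ priors, and proved that the log-likelihood ratio is asymptotically Gaussian there. A linear spectral statistic attains the optimal error \cite{CL}, and the fluctuation result extends to non-Gaussian noise with independent entries \cite{CHL}.

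A standard model for noise with dependent entries is the rotationally invariant (RI) \emph{trace ensemble}, whose density is proportional to $\exp(-\frac N2\Tr V(\bW))$. Wigner noise is the case of a quadratic potential $V$. For general RI noise the outliers of \eqref{eq:model} have been located \cite{BGN,BBCF}, and an outlier in a spectral gap can reveal a signal that the top eigenvalue misses \cite{Nad}. The limits of \emph{estimation} were predicted with the replica method in \cite{BCMS,BCMX}, and message passing algorithms whose fixed points match the prediction were analyzed in \cite{DLM}. For a different correlated model, sample covariance matrices, the best linear spectral statistic was found in \cite{Dob}.

These results leave open whether a signal that creates no outlier can be detected. To our knowledge, neither the detection threshold of \eqref{eq:model} nor its optimal test was known for any non-quadratic potential. There are two difficulties. First, the likelihood ratio is the partition function of a spin glass whose Hamiltonian is nonlinear in $\bu\bu^\UT$ and whose couplings are dependent, so the Gaussian cavity method of \cite{EKJ} does not apply. Second, contiguity concerns the logarithm of this partition function up to $O(1)$. The free energy formulas for RI spin glasses, proved at high temperature in \cite{BS,FW} and recently at all temperatures in \cite{OAI}, have accuracy $o(N)$.

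\paragraph{Our Contributions.}
This paper solves the detection problem for regular analytic trace ensembles, except on the phase boundary.
\begin{itemize}
\item \textbf{Sharp Detection Threshold:} Reliable detection is possible if there is an outlier or if an explicit function $\Psi$ on $(0,1]$ takes a positive value. It is impossible if there is no outlier and $\Psi$ is negative (Theorem~\ref{thm:threshold}). We assume no convexity of $V$ and no smallness of $\theta$.
\item \textbf{Likelihood Ratio and Optimal Test:} In the whole contiguous phase, the log-likelihood ratio equals $-\frac12\Tr\log\varphi(\bY)$ up to a deterministic constant and a vanishing error (Theorem~\ref{thm:LR}). Thus the eigenvectors are of no use for testing, and the optimal test needs no knowledge of the prior.
\item \textbf{Phenomena Absent from Wigner Noise:} The set of detectable signal strengths can be disconnected. Moreover, for every finitely supported prior, including the Rademacher prior, there is a noise ensemble in which the signal is detectable, but not from the eigenvalues (Proposition~\ref{prop:examples}).
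\end{itemize}

We use the following notation.

\noindent\emph{Algebra.} Vectors and matrices of dimension $N$ are in bold face. The Euclidean, operator and Frobenius norms are $\|\cdot\|$, $\|\cdot\|_{\rm op}$ and $\|\cdot\|_F$. Scalar functions act on symmetric matrices through their eigenvalues.

\noindent\emph{Probability and Analysis.} We write $\langle k\rangle_\mu=\int k\,d\mu$, and $d\bO$ for the Haar probability measure on $SO(N)$. Limits are taken as $N\to\infty$, and $o_P(1)$ denotes a term that tends to zero in probability. The positive constants $c,C$ do not depend on $N$ and may change from line to line.

\section{Preliminaries}

This section states our assumptions and defines the three functions in which the results are expressed: $\Gamma$ locates the outliers, $\varphi$ gives the optimal test, and $\Psi$ decides whether the eigenvectors are informative.

\subsection{Spiked model and assumptions}

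\begin{assumption}\label{ass:main}
The signal and the noise in \eqref{eq:model} are independent and satisfy the following.
\begin{enumerate}
\item[(a)] $\bu=\bm x/\|\bm x\|$, where the entries of $\bm x$ are i.i.d.\ copies of a sub-Gaussian variable $\mathsf X$ with $\E\mathsf X=0$ and $\E\mathsf X^2=1$. If $\bm x=\bm0$, we set $\bu=N^{-1/2}(1,\dots,1)$.
\item[(b)] $\bW$ has density proportional to $\exp(-\frac N2\Tr V(\bW))$ on the real symmetric matrices, where $V$ is real analytic and $\liminf_{|\lambda|\to\infty}V(\lambda)/\log|\lambda|>2$.
\item[(c)] The limiting spectral measure $\mu$ of $\bW$ is \emph{regular}. That is, its support is a union of disjoint intervals $[a_j,b_j]$, $j\le p$; on the support its density is $\mu(\lambda)=m(\lambda)\prod_j|(\lambda-a_j)(\lambda-b_j)|^{1/2}$ with $m$ smooth and positive; and the effective potential $V(\lambda)-2\int\log|\lambda-\lambda'|\,d\mu(\lambda')$ attains its minimum only on $\supp(\mu)$.
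\end{enumerate}
\end{assumption}

Condition (c) holds for generic analytic potentials \cite{KM}. The only facts about the eigenvalues of $\bW$ that we need are the following. Items 2 and 3 follow from the Laplace transform asymptotics in \cite[Theorems 1 and 2]{Shch}, item 1 is recalled in Section 3 of that paper, and item 3 goes back to \cite{Joh}.

\begin{fact}[Linear statistics]\label{fact:lss}
Under Assumption~\ref{ass:main}(b)--(c), the following hold for smooth compactly supported $k$.
\begin{enumerate}
\item With probability tending to one, all eigenvalues of $\bW$ lie in any given neighborhood of $\supp(\mu)$.
\item $\E(\Tr k(\bW)-N\langle k\rangle_\mu)^2\le C\|k\|_{C^6}^2$.
\item If $\supp(\mu)=[a,b]$ and $k(\frac{a+b}2+\frac{b-a}2\cos t)=\sum_{j\ge0}c_j\cos jt$, then $\Tr k(\bW)-N\langle k\rangle_\mu$ converges in law to a Gaussian variable with variance $\frac12\sum_jjc_j^2$.
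\end{enumerate}
\end{fact}

\begin{definition}[Strong detection and contiguity]
\emph{Strong detection} is possible if there are events $E_N$ with $\QQ_N(E_N)\to0$ and $\PP_N(E_N)\to1$. The two laws are \emph{mutually contiguous} if, for all events $E_N$, $\QQ_N(E_N)\to0$ is equivalent to $\PP_N(E_N)\to0$.
\end{definition}

\subsection{The Master Equation and the Spectral Measure of the Signal}

Let $G(z)=\int(z-\lambda)^{-1}d\mu(\lambda)$, and define
\begin{equation}\label{eq:phi}
\Gamma(z)\bydef1-\theta G(z),\qquad
\varphi(z)\bydef1-\theta V'(z)+\theta^2\int\frac{V'(z)-V'(\lambda)}{z-\lambda}\,d\mu(\lambda).
\end{equation}
Outliers appear at the real solutions of the master equation $\Gamma(z)=0$. The function $1-\varphi$ is the preprocessing function derived for estimation in \cite{BCMX}.

\begin{definition}[Spectral regimes]
We call $\theta$ \emph{supercritical} if $\Gamma$ has a zero in $\R\setminus\supp(\mu)$. We call it \emph{subcritical} if $\Gamma$ has no such zero and does not vanish at any endpoint $a_j$ or $b_j$. At most $2p$ values of $\theta$ are of neither type.
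\end{definition}

The next lemma identifies the limiting spectral measure of $\bY$ in the direction $\bu$. This measure appears in \cite{DLM}; we include the short proof.

\begin{lemma}\label{lem:nu}
Let $\theta$ be subcritical. Then $\Gamma$ has no zero in $\mathbb C\setminus\supp(\mu)$, and $\varphi(\lambda)=|\Gamma(\lambda+\ii0)|^2>0$ on $\supp(\mu)$. Moreover, $d\nu\bydef d\mu/\varphi$ is a probability measure, different from $\mu$, with Stieltjes transform $G/\Gamma$.
\end{lemma}
\seeapp{app:prelim}

\subsection{The Replica-Symmetric Potential}

With $\mathsf Z\sim\mathcal N(0,1)$ and $\mathsf X'$ a copy of $\mathsf X$, all independent, let
\[
\psi(s)\bydef\E\log\E_{\mathsf X'}\exp\Big(s\mathsf X\mathsf X'+\sqrt s\,\mathsf Z\mathsf X'-\frac s2\mathsf X'^2\Big)=\frac s2-I(\mathsf X;\sqrt s\,\mathsf X+\mathsf Z),
\]
where $I$ is mutual information. The function $\psi$ is convex and $C^1$ on $[0,\infty)$, with $\psi(0)=\psi'(0)=0$ and $\psi'\le\frac12$.

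\begin{definition}[Replica-symmetric potential]\label{def:Psi}
Let $\rho$ be a compactly supported probability measure on $(0,\infty)$ with $\langle1/d\rangle_\rho=1$, where $d$ denotes the integration variable. For $q\in[0,1)$, let $r(q)\ge0$ solve $\langle(d+r)^{-1}\rangle_\rho=1-q$, and set
\begin{equation}\label{eq:Psi}
S(q)\bydef\frac q{1-q}-r(q),\qquad
\Psi(q)\bydef\psi(S(q))-\frac12qS(q)+\frac12\int_0^qS(q')\,dq'.
\end{equation}
For subcritical $\theta$, we take $\rho$ to be the law of $\varphi(\lambda)$ with $\lambda\sim\mu$.
\end{definition}

The stationarity condition $q=2\psi'(S(q))$ is the fixed point equation predicted in \cite{BCMX}.

\begin{lemma}\label{lem:S}
The function $S$ extends to a smooth nondecreasing function on $[0,1]$, with $S(0)=0$ and $\int_0^1S=\langle\log d\rangle_\rho$. If $\mathsf X$ is Gaussian and $\rho$ is not a point mass, then $\Psi<0$ on $(0,1]$.
\end{lemma}
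\seeapp{app:prelim}

\section{Detection Limits under Rotationally Invariant Noise}

\subsection{The Detection Threshold}

\begin{theorem}[Detection threshold]\label{thm:threshold}
Under Assumption~\ref{ass:main}, the following hold.
\begin{enumerate}
\item If $\theta$ is supercritical, then strong detection is possible.
\item If $\theta$ is subcritical and $\Psi(q)>0$ for some $q\in(0,1]$, then strong detection is possible.
\item If $\theta$ is subcritical and $\Psi(q)<0$ for all $q\in(0,1]$, then $\PP_N$ and $\QQ_N$ are mutually contiguous.
\end{enumerate}
\end{theorem}
\seeapp{app:main}

\begin{remark}[Boundary cases]\label{rem:boundary}
The theorem leaves out the finitely many $\theta$ that are neither subcritical nor supercritical. It also leaves out the tie in which $\max\Psi=0$ is attained at some $q>0$.
\end{remark}

\subsection{The Likelihood Ratio and the Optimal Test}

For subcritical $\theta$, define the statistic
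\begin{equation}\label{eq:T}
T_N\bydef-\frac12\Big(\Tr\log\varphi(\bY)-N\langle\log\varphi\rangle_\mu\Big).
\end{equation}
Here $\log\varphi$ is extended from a neighborhood of $\supp(\mu)$ to a smooth compactly supported function. The choice of extension does not affect the results.

\begin{theorem}[Likelihood ratio]\label{thm:LR}
In case 3 of Theorem~\ref{thm:threshold}, let $L_N=d\PP_N/d\QQ_N$.
\begin{enumerate}
\item There is a bounded deterministic sequence $\beta_N$ such that, under both $\PP_N$ and $\QQ_N$,
\[
\log L_N=T_N-\beta_N+o_P(1).
\]
The test that rejects $\QQ_N$ when $T_N>\beta_N$ minimizes the sum of the two error probabilities up to $o(1)$.
\item Suppose that $\supp(\mu)=[a,b]$, and put
\[
-\frac12\log\varphi\Big(\frac{a+b}2+\frac{b-a}2\cos t\Big)=\sum_{j\ge0}c_j\cos jt,\qquad \varsigma^2\bydef\frac12\sum_{j\ge1}jc_j^2.
\]
Then one can take $\beta_N=\E_{\QQ_N}T_N+\varsigma^2/2$. The law of $\log L_N$ converges to $\mathcal N(-\varsigma^2/2,\varsigma^2)$ under $\QQ_N$ and to $\mathcal N(\varsigma^2/2,\varsigma^2)$ under $\PP_N$. The minimal sum of errors converges to $\operatorname{erfc}(\varsigma/\sqrt8)$.
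\end{enumerate}
\end{theorem}
\seeapp{app:main}

\begin{corollary}[Eigenvalue tests]\label{cor:eig}
For the Gaussian prior, $\PP_N$ and $\QQ_N$ are mutually contiguous at every subcritical $\theta$. For any prior, the same is true of the two laws of the eigenvalues.
\end{corollary}
\begin{proof}
The first claim follows from Theorem~\ref{thm:threshold} and Lemmas~\ref{lem:nu} and~\ref{lem:S}. By rotational invariance of $\bW$, the law of the eigenvalues of \eqref{eq:model} does not depend on the prior.
\end{proof}

\subsection{Example: Gaussian Wigner Noise}

Let $V(\lambda)=\lambda^2/2$. Then $\theta$ is subcritical exactly when $\theta<1$, and $\varphi(\lambda)=1-\theta\lambda+\theta^2$. The relation $G^{-1}(w)=w+1/w$ gives $S(q)=\theta^2q$, so $\Psi(q)=\psi(\theta^2q)-\theta^2q^2/4$. This is the potential that defines the contiguous region in \cite{EKJ}. Also $c_j=\theta^j/j$ for $j\ge1$, so $\varsigma^2=-\frac12\log(1-\theta^2)$. The minimal error is $\operatorname{erfc}(\frac14\sqrt{-\log(1-\theta^2)})$, as in \cite{JO,CL}.

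\subsection{Non-Monotone and Non-Spectral Detection}

Under Wigner noise, a weak spike can be simulated from a strong one by adding noise and rescaling, so detectability is monotone in $\theta$. In addition, the spectral threshold is optimal for the Rademacher prior \cite{PWBM}. Both statements fail for general RI noise.

\begin{proposition}\label{prop:examples}
Each of the following occurs for some polynomial potential satisfying Assumption~\ref{ass:main}.
\begin{enumerate}
\item \textbf{Non-monotone detectability.} For the Gaussian prior, there are $0<\theta_1<\theta_2<\theta_3$ such that strong detection is possible for $\theta\in(\theta_1,\theta_2)\cup(\theta_3,\infty)$, while the two laws are mutually contiguous for $\theta\in(0,\theta_1)\cup(\theta_2,\theta_3)$.
\item \textbf{Detection without outliers.} For a given finitely supported prior, $\supp(\mu)$ is an interval and strong detection is possible at $\theta=1/2$, while the two laws of the eigenvalues are mutually contiguous.
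\end{enumerate}
\end{proposition}
\seeapp{app:examples}

In the first example, an outlier leaves one interval of the spectrum at $\theta_1$, crosses the gap, and is absorbed by the next interval at $\theta_2$. That interval then holds one extra eigenvalue, but the number of its eigenvalues already fluctuates at order one under $\QQ_N$.

\section{The Eigenvector Problem}\label{sec:vec}

We prove Theorems~\ref{thm:threshold} and~\ref{thm:LR} by conditioning on the eigenvalues of $\bY=\bO\bm\Lambda\bO^\UT$. Under the spiked law, $\bO^\UT\bu$ then resembles the direction of a Gaussian vector with covariance $\varphi(\bm\Lambda)^{-1}$. The question becomes whether this bias in one unknown direction can be seen in $\bO$. This section answers that question.

\begin{definition}[Regular sequences]\label{def:regular}
A sequence $\bD=\operatorname{diag}(d_1,\dots,d_N)$ is \emph{regular with limit $\rho$} if the $d_i$ lie in a fixed interval $[d_-,d_+]\subset(0,\infty)$, their empirical law converges to $\rho$, and $\Tr\bD^{-1}=N+O(\sqrt N)$.
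\end{definition}

We use two probability densities with respect to the uniform measure on the unit sphere:
\[
f_{\bD}(\bw)\bydef\frac{\exp(-\frac N2\bw^\UT\bD\bw)}{Z(\bD)},\qquad
g_{\bD}(\bw)\bydef(\det\bD)^{1/2}(\bw^\UT\bD\bw)^{-N/2}.
\]
Here $Z(\bD)$ is the normalizing constant. If $\bz\sim\mathcal N(\bm0,\bD^{-1})$, then $g_{\bD}$ is the density of $\bz/\|\bz\|$, and $f_{\bD}$ is its conditional density given $\|\bz\|^2=N$. Averaging over the prior gives two probability densities on $SO(N)$:
\[
\ell^f_{\bD}(\bO)\bydef\E_{\bu}f_{\bD}(\bO^\UT\bu),\qquad
\ell^g_{\bD}(\bO)\bydef\E_{\bu}g_{\bD}(\bO^\UT\bu).
\]

\begin{proposition}[Exponential rate]\label{prop:rate}
Let $\bD$ be regular with limit $\rho$. Draw $\bu$ from the prior and then $\bO$ from $g_{\bD}(\bO^\UT\bu)\,d\bO$. Then $N^{-1}\log\ell^g_{\bD}(\bO)\to\max_{[0,1]}\Psi$ in probability. If $\Psi<0$ on $(0,1]$, then $\E(\bu^\UT\bu')^2\to0$, where $\bu'$ is a fresh sample from the posterior of $\bu$ given $\bO$.
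\end{proposition}
\seeapp{app:rate}

\begin{proposition}[Asymptotically uniform eigenvectors]\label{prop:haar}
Let $\bD$ be regular with limit $\rho$. If $\Psi<0$ on $(0,1]$, then $\int|\ell^f_{\bD}(\bO)-1|\,d\bO\to0$.
\end{proposition}
\seeapp{app:haar}

\begin{remark}[Relation to existing techniques]
Proposition~\ref{prop:rate} uses the adaptive interpolation method of \cite{BM}, in a form close to the Hamilton--Jacobi approach of \cite{Mou}. We interpolate the spectrum $\bD$ linearly to the identity, and the key observation is that the resulting nonlinearity is convex for every $\rho$. Integration by parts on the orthogonal group, a standard tool for Haar matrices, replaces Gaussian integration by parts; see \cite{OAI} for the free energy of the related model without a planted signal. Proposition~\ref{prop:haar} is a truncated second moment argument in the spirit of \cite{PWBM,Banks}. The Gaussian representation of $Z(\bD)$ is as in \cite{GM}, and the contour integral in Appendix~\ref{app:main} also appears in the replica computation of \cite{BCMX}.
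\end{remark}

\section{Conclusions and Future Work}

For a rank-one signal in a regular trace ensemble, the functions $\Gamma$ and $\Psi$ decide whether reliable detection is possible. In the contiguous phase, the single statistic $\Tr\log\varphi(\bY)$ is asymptotically sufficient for testing. The following questions remain open.
\begin{itemize}
\item \textbf{Phase Boundary:} Find the law of the likelihood ratio in the cases of Remark~\ref{rem:boundary}.
\item \textbf{Other Models:} Treat finite-rank signals, rectangular noise, and unknown potentials.
\item \textbf{Computational Limits:} Our test in case 2 of Theorem~\ref{thm:threshold} integrates over the prior and is not efficient. We do not know whether an efficient test exists there.
\end{itemize}

\appendix

\section{Proofs for Preliminaries}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:nu}]
The density of $\mu$ is H\"older continuous, so $G$ extends continuously to the real line from above. The effective potential is constant on $\supp(\mu)$, so the boundary value there is $G_+=V'/2-\ii\pi\mu$. Let $P(z)$ be the integral in \eqref{eq:phi}. Partial fractions give, for $z$ near but outside the support,
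\[
G(z)^2=\int\frac{2\operatorname{Re}G_+(\lambda)}{z-\lambda}\,d\mu(\lambda)=V'(z)G(z)-P(z).
\]
On the support this yields $P=G_+(V'-G_+)=|G_+|^2$, and hence $\varphi=|1-\theta G_+|^2$.

The imaginary part of $G$ is nonzero off the real line and in the interior of the support. Together with subcriticality, this shows that $\Gamma$ and its boundary values never vanish. Therefore $G/\Gamma$ is holomorphic off the support, continuous up to it from either side, and asymptotic to $1/z$. Its imaginary part is $\operatorname{Im}G/|\Gamma|^2$. By Cauchy's formula it is the Stieltjes transform of $d\mu/\varphi$, which thus has mass one. Finally, $\nu\ne\mu$ because $\Gamma\not\equiv1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:S}]
Put $\kappa=1/(1+r)$ and $A_\kappa=(1+\kappa(d-1))^{-1}$. Then
\[
1-q=\kappa\langle A_\kappa\rangle_\rho,\qquad S=\langle(d-1)A_\kappa\rangle_\rho/\langle A_\kappa\rangle_\rho.
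\]
The first expression has derivative $\langle A_\kappa^2\rangle_\rho>0$ for $\kappa\in[0,1]$. So $\kappa$ and $S$ are smooth functions of $q\in[0,1]$. For $q<1$, Jensen's inequality gives $S'(q)=(1-q)^{-2}-\langle(d+r)^{-2}\rangle_\rho^{-1}\ge0$, strictly unless $\rho$ is a point mass. Differentiation shows that
\[
\int_0^qS=-\log(1-q)-q+r(1-q)-\langle\log(1+r/d)\rangle_\rho,\qquad r=r(q).
\]
As $q\to1$, the product $r\cdot(1-q)$ tends to one, and the right side tends to $\langle\log d\rangle_\rho$. For Gaussian $\mathsf X$ we have $\psi'(s)=s/(2(1+s))$, so $\Psi'=\frac12S'\cdot(S/(1+S)-q)$. This is negative on $(0,1)$ because $S(q)<q/(1-q)$.
\end{proof}

\section{Proof of Proposition~\ref{prop:rate}}\label{app:rate}

\subsection{The Interpolating Model}

Write $\tau(k)=\langle k\rangle_\rho$. For $t\in[0,1]$ let $\omega_t(d)=td+\alpha_t$, where $\alpha_t\ge0$ is determined by $\tau(1/\omega_t)=1$. Then $\omega_0=1$ and $\omega_1(d)=d$, and $\omega_t(d)$ is smooth and positive on $[0,1]\times[d_-,d_+]$. We often drop the index $t$, and a dot denotes $\partial_t$. The normalization implies
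\begin{equation}\label{eq:norm}
\tau(\dot\omega/\omega^2)=0.
\end{equation}
Let $r=r_t(q)\in[0,\infty]$ solve $\tau(1/(\omega_t+r))=1-q$, and define
\[
H(t,q)\bydef\frac12\,\tau\Big(\frac{\dot\omega}{\omega}-\frac{\dot\omega}{\omega+r}\Big).
\]

\begin{lemma}[Convexity]\label{lem:H}
The function $H$ is smooth on $[0,1]^2$ and convex in $q$. Moreover, $H(t,0)=\partial_qH(t,0)=0$ and $2\int_0^1\partial_qH(t,q)\,dt=S(q)$.
\end{lemma}
\begin{proof}
Smoothness follows from the substitution $\kappa=1/(1+r)$, as in Lemma~\ref{lem:S}. For $q<1$, implicit differentiation gives
\[
2\,\partial_qH=\frac{\tau(\dot\omega\,(\omega+r)^{-2})}{\tau((\omega+r)^{-2})}=-\partial_tr_t(q).
\]
This vanishes at $q=0$ by \eqref{eq:norm}, and its integral over $t$ is $r_0(q)-r_1(q)=S(q)$. The ratio is the mean of $\dot\omega$ under the weights $(\omega+r)^{-2}d\rho$. Its derivative in $r$ is the covariance of $\dot\omega$ and $-2/(\omega+r)$ under these weights. Both functions are nondecreasing in $d$, so the covariance is nonnegative. Since $r$ increases with $q$, $H$ is convex in $q$.
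\end{proof}

Let $\bs=\sqrt N\bu$. At time $t$ we observe $\bO$, drawn from the density $p_t(\bO|\bs)\bydef g_{\omega_t(\bD)}(\bO^\UT\bu)$. We also observe $\bm y_h=h\bs+\bm B_h$, where $\bm B$ is an independent standard Brownian motion in $\R^N$. Define
\[
\mathcal Z(t,h)\bydef\E_{\bs'}\big[p_t(\bO|\bs')\,e^{\bm y_h^\UT\bs'-hN/2}\big],\qquad F_N(t,h)\bydef N^{-1}\E\log\mathcal Z(t,h),
\]
where $\bs'$ follows the prior. Then $\mathcal Z(1,0)=\ell^g_{\bD}(\bO)$, and $F_N\ge0$ because $NF_N$ is a relative entropy.

Let $\bm m$ and $\bm\Sigma$ be the posterior mean and covariance of $\bs$. Put $\bs^1=\bs$ and let $\bs^2,\bs^3$ be further posterior samples. By Bayes' rule, the three are i.i.d.\ given the observations. Set $R=(\bs^1)^\UT\bs^2/N$ and $q_N(t,h)=\E R=\E\|\bm m\|^2/N\in[0,1]$.

Let $\mathcal F_h$ be generated by $\bO$ and $(\bm y_s)_{s\le h}$. The standard filtering equations (see \cite{EM}) read $d\bm m=\bm\Sigma\,d\widetilde{\bm B}$ and $d\log\mathcal Z=\frac12\|\bm m\|^2dh+\bm m^\UT d\widetilde{\bm B}$, for an $\mathcal F_h$-Brownian motion $\widetilde{\bm B}$. Hence
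\begin{equation}\label{eq:dh}
\partial_hF_N=\tfrac12q_N,\qquad \partial_hq_N=N^{-1}\E\|\bm\Sigma\|_F^2\ge0.
\end{equation}
A direct expansion also gives
\begin{equation}\label{eq:thermal}
\frac{\|\bm\Sigma\|_F^2}{N^2}\le\operatorname{Var}(R\,|\,\mathcal F_h)=\frac{\|\bm\Sigma\|_F^2+2\bm m^\UT\bm\Sigma\bm m}{N^2}\le\frac{3\|\bm\Sigma\|_F}{N}.
\end{equation}

\subsection{Concentration}

\begin{lemma}\label{lem:conc}
Fix $\bar h<\infty$. Uniformly in $t\in[0,1]$ and $h\in[0,\bar h]$:
\begin{enumerate}
\item $F_N(0,h)\to\psi(h)$;
\item $\E|\log\mathcal Z(t,h)-NF_N(t,h)|=o(N)$;
\item $\int_0^{\bar h}\operatorname{Var}(R)\,dh\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Proof of Claim (1).} Let $\bm x_s=(1-s)\bm x+s\bs$, and let $I(s)$ be the mutual information between $\bm x$ and $\bm y=\sqrt h\,\bm x_s+\bm z$, where $\bm z$ is standard Gaussian. Then $I(0)=N(h/2-\psi(h))$ and $I(1)=N(h/2-F_N(0,h))$. Differentiating the entropy of $\bm y$ gives $I'(s)=h\,\E[(\bs-\bm x)^\UT(\bm x_s-\E[\bm x_s|\bm y])]$. Since $\E\|\bs-\bm x\|^2=\E(\|\bm x\|-\sqrt N)^2=O(1)$, we have $I'(s)=O(\sqrt N)$.

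\textbf{Proof of Claim (2).} The function $\log\mathcal Z$ is $\sqrt N$-Lipschitz in $\bm y_h$, and $CN$-Lipschitz in $\bO$ for the operator norm. Given $\bu$ and $\bw=\bO^\UT\bu$, the matrix $\bO$ is uniform on a coset of $SO(N-1)$. Concentration on this group \cite[Section 4.4]{AGZ} and the Gaussian Poincar\'e inequality bound the conditional variance by $CN$.

The conditional mean is $CN$-Lipschitz in $\bu$ and in $\bw$, as one sees by coupling through planar rotations. The vector $\bw$ is independent of $\bu$ and has the law of $\bz/\|\bz\|$ with $\bz\sim\mathcal N(\bm0,\omega_t(\bD)^{-1})$. By the Gaussian Poincar\'e inequality, it contributes a variance of at most $CN^2\E\|\bz\|^{-2}=O(N)$.

Finally, $\E[\log\mathcal Z|\bu]$ is $CN$-Lipschitz and invariant under permutations of the entries of $\bu$. The empirical law of the entries of $\bs$ converges to that of $\mathsf X$ in Wasserstein-2 distance. Thus two independent copies of $\bu$, once sorted, are at expected distance $o(1)$. The claim follows.

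\textbf{Proof of Claim (3).} By \eqref{eq:dh}, $\int_0^{\bar h}N^{-2}\E\|\bm\Sigma\|_F^2\,dh\le1/N$. In view of \eqref{eq:thermal}, it remains to control $\E[R|\mathcal F_h]=\|\bm m\|^2/N\in[0,1]$. Since $\|\bm m\|^2$ is a submartingale, for $\delta>0$,
\[
\tfrac\delta2\|\bm m\|^2\le\E[\log\mathcal Z(t,h+\delta)-\log\mathcal Z(t,h)\,|\,\mathcal F_h].
\]
By Claim (2), the right side is within $o(N)$ in $L^1$ of its mean. That mean is at most $\frac\delta2Nq_N(t,h+\delta)$. A centered variable has $L^1$ norm equal to twice the mean of its positive part, so
\[
\E\big|\|\bm m\|^2/N-q_N(t,h)\big|\le2\big(q_N(t,h+\delta)-q_N(t,h)\big)+o(1)/\delta.
\]
The integral over $h$ is at most $2\delta+o(1)/\delta$. Let $N\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{The Derivative along the Interpolation}

\begin{lemma}\label{lem:HJ}
Let $\epsilon_N(t,h)\bydef\partial_tF_N(t,h)-H(t,q_N(t,h))$. Then $\int_0^1\int_0^{\bar h}|\epsilon_N|\,dh\,dt\to0$ for every $\bar h<\infty$.
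\end{lemma}
\begin{proof}
For continuous $k$ on $[d_-,d_+]$, write
\[
[\bm a,\bm b]_k\bydef N^{-1}\bm a^\UT\bO k(\bD)\bO^\UT\bm b,\qquad R_k\bydef[\bs^1,\bs^2]_k,\qquad \bm M\bydef\bO\omega(\bD)\bO^\UT.
\]
For antisymmetric $\bm A$, let $\partial_{\bm A}$ be the derivative along $\bO\mapsto e^{s\bm A}\bO$ at $s=0$. From the definition of $p_t$,
\begin{equation}\label{eq:dA}
\partial_{\bm A}\log p_t(\bO|\bs')=-\frac{\bs'^\UT\bm A\bm M\bs'}{[\bs',\bs']_\omega}.
\end{equation}

\emph{Step 1 (An exact formula).} Put $\chi=\dot\omega/\omega$. For standard Gaussian $\bz$, the direction $\bw_t$ of $\omega_t(\bD)^{-1/2}\bz$ has density $g_{\omega_t(\bD)}$. It solves
\[
\dot\bw=-\tfrac12\big(\chi(\bD)\bw-(\bw^\UT\chi(\bD)\bw)\bw\big).
\]
Start from a Haar matrix $\bO_0$ and solve
\[
\dot\bO=\bm A\bO,\qquad \bm A=\tfrac12\big(\bO\chi(\bD)\bO^\UT\bu\bu^\UT-\bu\bu^\UT\bO\chi(\bD)\bO^\UT\big).
\]
Then $\bO_t^\UT\bu$ solves the equation for $\bw_t$, and the flow commutes with left multiplication by rotations that fix $\bu$. Hence $\bO_t$ has density $p_t(\cdot|\bs)$. Differentiate $\log\mathcal Z$ along this flow. The explicit dependence on $t$ contributes $\E\,\partial_t\log p_t(\bO|\bs^2)$, which is the mean of a score and so is zero. By \eqref{eq:dA}, the motion of $\bO$ gives
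\begin{equation}\label{eq:dt}
\partial_tF_N=\frac12\,\E\,\frac{R_1R_{\dot\omega}-R_\chi R_\omega}{[\bs^2,\bs^2]_\omega}.
\end{equation}
In particular, $\epsilon_N$ is uniformly bounded. By Lemma~\ref{lem:conc}(3), it suffices to prove that $\epsilon_N(t_N,h_N)\to0$ along any (sub)sequence for which $\operatorname{Var}(R)\to0$. We may assume that $t_N\to t$ and $q_N(t_N,h_N)\to q$. Below, $\simeq$ means that the difference of two bounded random variables tends to zero in $L^2$.

\emph{Step 2 (Consequences of concentration).} By \eqref{eq:thermal}, $\E\|\bm\Sigma\|_{\rm op}/N\to0$. For $a\ne b$, the conditional variance of $[\bs^a,\bs^b]_k$ given the observations is at most $C\|\bm\Sigma\|_{\rm op}/N$. Also, $\bO^\UT\bs^a/\sqrt N$ has the law of $\bw_{t_N}$, to which the law of large numbers applies. Thus
\begin{equation}\label{eq:reps}
[\bs^a,\bs^b]_k\simeq[\bm m,\bm m]_k\quad(a\ne b),\qquad[\bs^a,\bs^a]_k\simeq\tau(k/\omega).
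\end{equation}
Let $\bv=\bs^1-\bs^2$ and $e_k=\frac12[\bv,\bv]_k$. Then \eqref{eq:reps} gives
\begin{equation}\label{eq:v}
[\bs^1,\bv]_k\simeq e_k,\qquad[\bs^2,\bv]_k\simeq-e_k,\qquad[\bs^3,\bv]_k\simeq0,\qquad R_k\simeq\tau(k/\omega)-e_k.
\end{equation}

\emph{Step 3 (Integration by parts).} We claim that
\begin{equation}\label{eq:ward}
B_k\bydef\tau(k)e_1-e_k-e_1e_{k\omega}+e_ke_\omega\simeq0.
\end{equation}
Given $(\bs^1,\bs^2,\bm y_h)$, the density of $\bO$ is proportional to $\Pi\bydef p_t(\bO|\bs^1)p_t(\bO|\bs^2)/\mathcal Z$. Let $\bm K=\bO k(\bD)\bO^\UT$ and $\partial_{ij}=\partial_{\bm E_{ij}-\bm E_{ji}}$, where $\bm E_{ij}$ are the matrix units. Invariance of the Haar measure gives
\[
\sum_{i,j}\int\partial_{ij}\big(v_i(\bm K\bv)_j\,B_k\,\Pi\big)\,d\bO=0.
\]
We apply the product rule. Since $\partial_{\bm A}\bm K=\bm A\bm K-\bm K\bm A$, the first factor contributes
\[
\sum_{i,j}v_i\,\partial_{ij}(\bm K\bv)_j=\|\bv\|^2\Tr\bm K-N\bv^\UT\bm K\bv=2N^2\big(\tau(k)e_1-e_k+o(1)\big).
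\]
The other derivatives combine into $\partial_{\bm A}$ with $\bm A=\bv(\bm K\bv)^\UT-(\bm K\bv)\bv^\UT$. We have $\|\bm A\|_{\rm op}=O(N)$, so $\partial_{\bm A}B_k=O(N)$. By \eqref{eq:dA}, $\partial_{\bm A}\log p_t(\bO|\bs^a)=-N^2\Xi_a$, where
\[
\Xi_a\bydef\frac{[\bs^a,\bv]_1[\bs^a,\bv]_{k\omega}-[\bs^a,\bv]_k[\bs^a,\bv]_\omega}{[\bs^a,\bs^a]_\omega}.
\]
Likewise, $\partial_{\bm A}\log\mathcal Z$ is the average of $-N^2\Xi_3$ over $\bs^3$. Dividing by $N^2$, we obtain
\[
\E\big[B_k\big(2\tau(k)e_1-2e_k-\Xi_1-\Xi_2+\Xi_3\big)\big]\to0.
\]
By \eqref{eq:reps} and \eqref{eq:v}, $\Xi_1\simeq\Xi_2\simeq e_1e_{k\omega}-e_ke_\omega$ and $\Xi_3\simeq0$. Hence $\E B_k^2\to0$, which is \eqref{eq:ward}.

\emph{Step 4 (Identification of the limit).} The map $k\mapsto e_k$ is a random nonnegative measure on $[d_-,d_+]$ of mass at most two. Let $e$ be a subsequential limit in law. Almost surely $e_1=1-q$, because $R_1=R\simeq q$. Also $1-e_\omega\ge0$, because $R_\omega\simeq[\bm m,\bm m]_\omega\ge0$. Applying \eqref{eq:ward} to a countable dense set of functions $k$ gives the identity of measures
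\[
(e_1\omega+1-e_\omega)\,e=e_1\,\rho.
\]
If $q<1$, then $e=\rho/(\omega+r)$ with $r=(1-e_\omega)/e_1\ge0$, and the value of the mass forces $r=r_t(q)$. If $q=1$, then $e=0$, which is the same formula with $r=\infty$. Therefore
\[
R_k\simeq Q_k\bydef\tau\Big(\frac k\omega-\frac k{\omega+r}\Big).
\]
For $q<1$ put $J=\tau(\dot\omega/(\omega(\omega+r)))$. Then $Q_1=q$, $Q_{\dot\omega}=rJ$ and $Q_\omega=(1-q)r$, while $Q_\chi=-J$ by \eqref{eq:norm}. So \eqref{eq:dt} converges to $\frac12rJ=H(t,q)$. For $q=1$ we have $Q_1=1$ and $Q_\chi=0$, and the limit is again $\frac12Q_{\dot\omega}=H(t,1)$.
\end{proof}

\subsection{Conclusion of the Proof}

Let $\xi(q)=\int_0^qS$. By Lemma~\ref{lem:H}, $\xi(q)=2\int_0^1H(t,q)\,dt$. We first show that for each $h_1\ge0$,
\begin{equation}\label{eq:limit}
F_N(1,h_1)\to\Phi(h_1)\bydef\max_{q\in[0,1]}\Big\{\psi(h_1+S(q))-\tfrac12qS(q)+\tfrac12\xi(q)\Big\}.
\end{equation}
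Along a path $h(t)$ with $h(1)=h_1$, write $q_t=q_N(t,h(t))$. Then
\begin{equation}\label{eq:path}
\frac d{dt}F_N(t,h(t))=H(t,q_t)+\tfrac12q_t\dot h(t)+\epsilon_N(t,h(t)).
\end{equation}

\paragraph{Lower bound.} Let $q$ attain the maximum in \eqref{eq:limit}, and take $\dot h=-2\partial_qH(t,q)$. Then $h(0)=h_1+S(q)$. By convexity, \eqref{eq:path} is at least $H(t,q)-q\,\partial_qH(t,q)+\epsilon_N$. Integration gives
\[
F_N(1,h_1)\ge F_N(0,h_1+S(q))-\tfrac12qS(q)+\tfrac12\xi(q)+\int_0^1\epsilon_N(t,h(t))\,dt.
\]

\paragraph{Upper bound.} Solve $\dot h=-2\partial_qH(t,q_N(t,h))$ backward from $h(1)=h_1$. By Lemma~\ref{lem:H}, $h(t)\in[h_1,h_1+S(1)]$, so $h(0)=h_1+S(q)$ for some $q\in[0,1]$. By convexity, \eqref{eq:path} is at most $H(t,q)+\frac12q\dot h+\epsilon_N$. Integration and Lemma~\ref{lem:conc}(1) give
\[
F_N(1,h_1)\le\Phi(h_1)+o(1)+\int_0^1\epsilon_N(t,h(t))\,dt.
\]

\paragraph{Error terms.} Let $h_1$ range over a short interval, keeping $q$ fixed in the lower bound. For the first family of paths, $\partial h(t)/\partial h_1=1$. For the second, $\partial h(t)/\partial h_1=\exp(2\int_t^1\partial_q^2H\,\partial_hq_N)\ge1$ by convexity and \eqref{eq:dh}. By a change of variables and Lemma~\ref{lem:HJ}, both error terms vanish on average over the interval. All other terms are $\frac12$-Lipschitz in $h_1$. Shrinking the interval proves \eqref{eq:limit}. With Lemma~\ref{lem:conc}(2) at $(t,h)=(1,0)$, this proves the first assertion of Proposition~\ref{prop:rate}.

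\paragraph{Vanishing overlap.} Suppose that $\Psi<0$ on $(0,1]$. Then any maximizer $q_h$ for $\Phi(h)$ tends to zero as $h\to0$. Hence $\Phi(h)\le\Psi(q_h)+h\psi'(h+S(q_h))\le o(h)$. From \eqref{eq:dh} and $F_N\ge0$, we get $\limsup_Nq_N(1,h)\le2\Phi(2h)/h$. The quantity $\E R^2=N^{-2}\E\|\E[\bs\bs^\UT|\mathcal F_h]\|_F^2$ is nondecreasing in $h$. Its value at $h=0$ is therefore at most its average over $[0,h]$. By Lemma~\ref{lem:conc}(3), that average is at most $q_N(1,h)^2+o(1)$. Let $N\to\infty$ and then $h\to0$. \qed

\section{Proof of Proposition~\ref{prop:haar}}\label{app:haar}

\begin{lemma}\label{lem:sphere}
Let $\bD$ be regular with limit $\rho$, and put $v=\langle d^{-2}\rangle_\rho$.
\begin{enumerate}
\item If $\Tr\bD^{-1}=N+b\sqrt N+o(\sqrt N)$, then $Z(\bD)=(1+o(1))\,e^{-N/2}(\det\bD)^{-1/2}v^{-1/2}e^{-b^2/(4v)}$.
\item $f_{\bD}\le Cg_{\bD}$.
\item If $\bw$ has density $f_{\bD}$ and $\|\bm e\|=1$, then $\Pr(\sqrt N|\bw^\UT\bm e|\ge s)\le Ce^{-d_-s^2/2}$ for all $s\ge0$.
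\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bz\sim\mathcal N(\bm0,\bD^{-1})$, and let $p_{\bD}$ be the density of $\|\bz\|^2$. Polar coordinates give
\[
Z(\bD)=e^{-N/2}(\det\bD)^{-1/2}\,p_{\bD}(N)/p_{\bm I}(N).
\]
For any shift $\bm a$ and $N\ge4$, the characteristic function of $\|\bz+\bm a\|^2/\sqrt N$ has modulus at most $(1+cs^2/N)^{-N/4}\le(1+cs^2/4)^{-1}$. By Fourier inversion, the density of $\|\bz+\bm a\|^2$ is at most $C/\sqrt N$. In the setting of Claim 1, the central limit theorem and dominated convergence also give $\sqrt Np_{\bD}(N)\to(4\pi v)^{-1/2}e^{-b^2/(4v)}$. This proves Claim 1. Passing to subsequences shows that $p_{\bD}(N)\ge c/\sqrt N$ for any regular sequence.

With $a=\bw^\UT\bD\bw$, we have $f_{\bD}/g_{\bD}=(p_{\bm I}(N)/p_{\bD}(N))\,e^{-N(a-1-\log a)/2}\le C$, which is Claim 2. Tilting $\bz$ by $e^{s\bz^\UT\bm e}$ shifts its mean. The two density bounds therefore give $\E[e^{s\bz^\UT\bm e}\mid\|\bz\|^2=N]\le Ce^{s^2/(2d_-)}$, and Claim 3 follows from Markov's inequality.
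\end{proof}

We now prove the proposition, dropping the index $\bD$. Let $\E^f$ denote expectation when $\bu$ follows the prior and $\bO$ has conditional density $f(\bO^\UT\bu)$. For a small $\varepsilon>0$ to be chosen, define
\[
\ell_\varepsilon(\bu,\bO)\bydef\E_{\bu'}\big[f(\bO^\UT\bu')\,\bm1\{|\bu^\UT\bu'|\le\varepsilon\}\big]\le\ell^f(\bO).
\]

\paragraph{1. Large overlaps are negligible.} Let $A(\bO)=\E_{\bu,\bu'}[f(\bO^\UT\bu)f(\bO^\UT\bu')\bm1\{|\bu^\UT\bu'|>\varepsilon\}]$, with $\bu,\bu'$ independent samples from the prior. Let $\pi_\varepsilon(\bO)$ be the probability that two posterior samples in the model of Proposition~\ref{prop:rate} have absolute overlap above $\varepsilon$. We have $A\le(\ell^f)^2$, and $A\le C(\ell^g)^2\pi_\varepsilon$ by Lemma~\ref{lem:sphere}(2). By Proposition~\ref{prop:rate},
\begin{equation}\label{eq:far}
\E^f\Big[1-\frac{\ell_\varepsilon}{\ell^f}\Big]=\int\frac A{\ell^f}\,d\bO\le\int\sqrt A\,d\bO\le C\int\ell^g\sqrt{\pi_\varepsilon}\,d\bO\to0.
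\end{equation}

\paragraph{2. The truncated second moment.} For unit vectors with $\bu^\UT\bu'=q$, the matrix $\bu\bu^\UT+\bu'\bu'^\UT$ has eigenvalues $1\pm q$ on their span. Thus, for a uniformly random orthonormal pair $(\bw_1,\bw_2)$,
\[
\kappa_N(q)\bydef\int f(\bO^\UT\bu)f(\bO^\UT\bu')\,d\bO
=Z(\bD)^{-2}\,\E\,e^{-\frac N2[(1+q)\bw_1^\UT\bD\bw_1+(1-q)\bw_2^\UT\bD\bw_2]}.
\]
This function is convex and even, hence nondecreasing in $|q|$.

Let $R_0$ be the overlap of two independent uniform unit vectors, and let $\bw,\bw'$ be independent with density $f$. By rotational invariance, $\kappa_N$ is the density of the law of $\bw^\UT\bw'$ with respect to that of $R_0$. For $q\ge0$, Lemma~\ref{lem:sphere}(3) then gives
\[
\kappa_N(q)\Pr(|R_0|\ge q)\le\Pr(|\bw^\UT\bw'|\ge q)\le Ce^{-d_-Nq^2/2}.
\]
The density of $R_0$ is at least $c\sqrt N(1-q^2)^{N/2}$. Integrating it over $[q,q+N^{-1/2}]$ shows that $\Pr(|R_0|\ge q)\ge ce^{-(1+d_-/2)Nq^2/2}$ for $q\le\varepsilon$, provided that $\varepsilon$ is small. Hence
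\begin{equation}\label{eq:kappa}
\kappa_N(s/\sqrt N)\le Ce^{(1-d_-/2)s^2/2},\qquad|s|\le\varepsilon\sqrt N.
\end{equation}
By convexity, every subsequence has a further subsequence along which $\kappa_N(\cdot/\sqrt N)$ converges locally uniformly, say to $\kappa_\infty$. We have $\E\kappa_N(R_0)=1$, and $\sqrt NR_0$ converges in law to $\mathsf Z\sim\mathcal N(0,1)$. Fatou's lemma gives $\E\kappa_\infty(\mathsf Z)\le1$.

For independent samples from the prior, $\sqrt N\bu^\UT\bu'$ also converges in law to $\mathsf Z$. For any $\delta>0$, the event $\|\bm x\|^2<(1-\delta)N$ has exponentially small probability, and $\log\E e^{s\mathsf X\mathsf X'}\le(1+\delta)s^2/2$ for small $|s|$. After decreasing $\varepsilon$, Chernoff's bound therefore gives
\[
\Pr(\sqrt N|\bu^\UT\bu'|\ge s)\le Ce^{-(1-d_-/4)s^2/2},\qquad0\le s\le\varepsilon\sqrt N.
\]
Note that $d_-\le1$. With \eqref{eq:kappa}, the last bound makes $\kappa_N(\bu^\UT\bu')\bm1\{|\bu^\UT\bu'|\le\varepsilon\}$ uniformly integrable. Its mean is $\E^f\ell_\varepsilon$, and it tends to $\E\kappa_\infty(\mathsf Z)$ along the subsequence. Hence $\limsup\E^f\ell_\varepsilon\le1$.

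\paragraph{3. Conclusion.} We have $\min(\ell^f,3)\le\ell_\varepsilon+3(1-\ell_\varepsilon/\ell^f)$ and $\E^f[1/\ell^f]=1$. Together with \eqref{eq:far}, this gives
\[
\limsup\,\E^f\big[\min(\ell^f,3)+1/\ell^f-2\big]\le0.
\]
The function $\min(x,3)+1/x-2$ is nonnegative, and it is bounded away from zero outside any neighborhood of $x=1$. So $\ell^f\to1$ in probability under $\E^f$, and $\int|\ell^f-1|\,d\bO=2\,\E^f(1-1/\ell^f)_+\to0$. \qed

\section{Proof of Theorems~\ref{thm:threshold} and~\ref{thm:LR}}\label{app:main}

\subsection{Outliers}

We use the standard argument of \cite{BGN}. In the spiked model, let $G_{\bW}(z)=\bu^\UT(z-\bW)^{-1}\bu$. Then
\begin{equation}\label{eq:SM}
\frac{\det(z-\bY)}{\det(z-\bW)}=1-\theta G_{\bW}(z),\qquad
\bu^\UT(z-\bY)^{-1}\bu=\frac{G_{\bW}(z)}{1-\theta G_{\bW}(z)}.
\end{equation}
The coordinates of $\bu$ in the eigenbasis of $\bW$ are uniform on the sphere. Conditionally on the eigenvalues,
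\begin{equation}\label{eq:quad}
\E\big|\bu^\UT k(\bW)\bu-N^{-1}\Tr k(\bW)\big|^2\le2\|k(\bW)\|_{\rm op}^2/N.
\end{equation}
By Fact~\ref{fact:lss}, equicontinuity and decay at infinity, $G_{\bW}\to G$ in probability, uniformly on each closed set disjoint from $\supp(\mu)$.

On $\R\setminus\supp(\mu)$ we have $\Gamma'>0$. If $\theta$ is supercritical, then $\Gamma$ changes sign on a compact interval disjoint from the support. With probability tending to one, this interval contains an eigenvalue under $\PP_N$, by \eqref{eq:SM}, and contains none under $\QQ_N$. This proves case 1 of Theorem~\ref{thm:threshold}.

From now on $\theta$ is subcritical. By \eqref{eq:SM}, the eigenvalues of $\bY$ then lie in any given neighborhood of $\supp(\mu)$ with $\PP_N$-probability tending to one.

\subsection{Expansion of the Likelihood}

Let $U_j=\{z\in\mathbb C:\operatorname{dist}(z,\supp(\mu))\le j\delta_0\}$. Choose $\delta_0>0$ so small that $U_3$ has $p$ components, $V$ is holomorphic and $\operatorname{Re}\varphi>0$ near $U_3$, and the extension in \eqref{eq:T} equals $\log\varphi$ on $U_3\cap\R$. Let $\mathcal C=\partial U_3$, positively oriented.

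Call $\bY$, or its spectrum, \emph{admissible} if all eigenvalues lie in $U_1$ and
\[
\oint_{\partial U_2}\big|\Tr(z-\bY)^{-1}-NG(z)\big|\,|dz|\le N^{1/4}.
\]
For admissible $\bY=\bO\bm\Lambda\bO^\UT$ and $k$ holomorphic near $U_2$, Cauchy's formula gives
\begin{equation}\label{eq:adm}
|\Tr k(\bY)-N\langle k\rangle_\mu|\le N^{1/4}\sup_{U_2}|k|.
\end{equation}
We set $\bD=\varphi(\bm\Lambda)$. Along any sequence of admissible spectra, $\bD$ is regular, its limit $\rho$ is the law of $\varphi$ under $\mu$, and $\Tr\bD^{-1}=N+O(N^{1/4})$. A limit that holds along all such sequences holds uniformly over admissible spectra. Under $\QQ_N$ we may take $\bO$ to be Haar on $SO(N)$ and independent of $\bm\Lambda$.

For admissible $\bY$ and a unit vector $\bu$, define a continuous function on $\mathcal C$ by
\[
\eta(z)\bydef\sqrt N\Big(\bu^\UT(z-\bY)^{-1}\bu-\frac{G(z)}{\Gamma(z)}\Big).
\]

\begin{lemma}[Tightness]\label{lem:tight}
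Under both laws, $\bY$ is admissible with probability tending to one, and $T_N$ is tight. In the spiked model, with $\bu$ the true signal, $\|\eta\|_\infty$ is tight.
\end{lemma}
\begin{proof}
Under $\QQ_N$, apply Fact~\ref{fact:lss}(1)--(2), using a smooth cutoff of $(z-\lambda)^{-1}$, and Markov's inequality. Under $\PP_N$, use in addition the absence of outliers and the interlacing bound $|\Tr k(\bY)-\Tr k(\bW)|\le\int|k'|$. On the event that $\bW$ is admissible, \eqref{eq:quad} and \eqref{eq:adm} bound the second moments of $\sqrt N(G_{\bW}-G)$ and of its derivative uniformly on $\mathcal C$. So its supremum is tight. Since $\Gamma\ne0$ on $\mathcal C$, the last claim follows from \eqref{eq:SM}.
\end{proof}

The joint law of $(\bY,\bu)$ in the spiked model has density
\[
L_N(\bY,\bu)\bydef e^{-N\Delta/2},\qquad\Delta\bydef\Tr V(\bY-\theta\bu\bu^\UT)-\Tr V(\bY),
\]
with respect to the product of $\QQ_N$ and the prior. Thus $L_N=\E_{\bu}L_N(\bY,\bu)$.

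\begin{lemma}[Local form of the likelihood]\label{lem:expand}
There are a continuous function $\mathcal Q:C(\mathcal C)\to\R$ and a deterministic sequence $\beta_N'$, neither depending on the prior, such that for each $K<\infty$,
\[
L_N(\bY,\bu)=\exp\big(T_N-\beta'_N+\mathcal Q(\eta)+o(1)\big)\,f_{\bD}(\bO^\UT\bu),
\]
uniformly over admissible $\bY$ and unit vectors $\bu$ with $\|\eta\|_\infty\le K$.
\end{lemma}
\begin{proof}
On $\mathcal C$ we have
\[
\frac{\det(z-\bY+\theta\bu\bu^\UT)}{\det(z-\bY)}=1+\theta\bu^\UT(z-\bY)^{-1}\bu=\frac1{\Gamma(z)}\Big(1+\frac{\theta\Gamma(z)\eta(z)}{\sqrt N}\Big).
\]
The function $\Gamma$ is holomorphic and nonzero outside $\supp(\mu)$ and tends to one at infinity. So its winding numbers along the components of $\mathcal C$ sum to zero. The last factor is uniformly close to one. By the argument principle, all eigenvalues of $\bY-\theta\bu\bu^\UT$ lie inside $\mathcal C$. Integrating $V$ against the logarithmic derivative of the display, and then integrating by parts, gives
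\[
\Delta=-\frac1{2\pi\ii}\oint_{\mathcal C}V\frac{\Gamma'}\Gamma\,dz-\frac1{2\pi\ii}\oint_{\mathcal C}V'\log\Big(1+\frac{\theta\Gamma\eta}{\sqrt N}\Big)dz.
\]
The first term is a constant. In the second we expand the logarithm. For real $\lambda$ inside $\mathcal C$, the residue theorem and \eqref{eq:phi} give
\[
\frac\theta{2\pi\ii}\oint_{\mathcal C}\frac{V'(z)\Gamma(z)}{z-\lambda}\,dz=1-\varphi(\lambda).
\]
By Lemma~\ref{lem:nu}, $\eta/\sqrt N$ is the Stieltjes transform of the difference between the spectral measure of $\bY$ at $\bu$ and $\nu$. Since $\langle\varphi\rangle_\nu=1$, we obtain
\[
-\frac N2\Delta=\text{const}\cdot N-\frac N2\bu^\UT\varphi(\bY)\bu+\mathcal Q(\eta)+O(N^{-1/2}),\qquad
\mathcal Q(\eta)\bydef-\operatorname{Re}\frac{\theta^2}{8\pi\ii}\oint_{\mathcal C}V'\Gamma^2\eta^2\,dz.
\]
Finally, $e^{-N\bu^\UT\varphi(\bY)\bu/2}=Z(\bD)f_{\bD}(\bO^\UT\bu)$. By Lemma~\ref{lem:sphere}(1) with $b=0$, $\log Z(\bD)$ equals $T_N+o(1)$ plus a deterministic term.
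\end{proof}

The next lemma shows that the factor $e^{\mathcal Q(\eta)}$ averages to a constant. The idea is to apply Proposition~\ref{prop:haar} to perturbations of $\bD$ of size $N^{-1/2}$.

\begin{lemma}\label{lem:post}
Suppose that $\Psi<0$ on $(0,1]$. There is a random element $\eta_\infty$ of $C(\mathcal C)$ such that, for every bounded continuous $X:C(\mathcal C)\to\R$, under $\QQ_N$,
\[
\E_{\bu}\big[f_{\bD}(\bO^\UT\bu)X(\eta)\big]=\E X(\eta_\infty)+o_P(1).
\]
\end{lemma}
\begin{proof}
Fix a sequence of admissible spectra. The left side defines a finite measure $\mathfrak m_{\bO}$ on $C(\mathcal C)$. A real linear functional of finitely many values of $\eta$ has the form $\sqrt N\bu^\UT k(\bY)\bu$, where $k$ is holomorphic near $U_2$, real on $\R$, and $\langle k/\varphi\rangle_\mu=0$. The integral of its exponential under $\mathfrak m_{\bO}$ is
\[
\frac{Z(\bD')}{Z(\bD)}\,\ell^f_{\bD'}(\bO),\qquad\bD'\bydef\bD-\frac{2k(\bm\Lambda)}{\sqrt N}.
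\]
The sequence $\bD'$ is regular with the same limit $\rho$, and $\Tr\bD'^{-1}=N+2\langle k/\varphi^2\rangle_\mu\sqrt N+o(\sqrt N)$. By Proposition~\ref{prop:haar}, $\ell^f_{\bD'}(\bO)\to1$ in probability. Expanding the determinant in Lemma~\ref{lem:sphere}(1) to second order and using \eqref{eq:adm} gives
\begin{equation}\label{eq:laplace}
\frac{Z(\bD')}{Z(\bD)}\to\exp\Big(\langle k^2/\varphi^2\rangle_\mu-\frac{\langle k/\varphi^2\rangle_\mu^2}{\langle1/\varphi^2\rangle_\mu}\Big).
\end{equation}
This is a Gaussian Laplace transform that does not depend on the chosen spectra.

The left side of \eqref{eq:laplace} is the Laplace transform under the probability measure $\bar{\mathfrak m}=\int\mathfrak m_{\bO}\,d\bO$. The same computation bounds it uniformly for $k$ in a bounded family. Taking for $k$ the centered real and imaginary parts of $\pm(z-\lambda)^{-1}$ and $\pm(z-\lambda)^{-2}$, $z\in\mathcal C$, shows that $\oint_{\mathcal C}(|\eta|^2+|\eta'|^2)|dz|$ has bounded mean under $\bar{\mathfrak m}$. Hence $\bar{\mathfrak m}$ is tight in $C(\mathcal C)$, and it converges to the law of a Gaussian element $\eta_\infty$.

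The Laplace transforms of the finite-dimensional marginals of $\mathfrak m_{\bO}$, including its total mass, converge in probability to those of $\eta_\infty$. This proves the lemma when $X$ depends on finitely many values of $\eta$. On a compact set, a general $X$ is a uniform limit of such functions with the same bound, by the Stone--Weierstrass theorem. By tightness of $\bar{\mathfrak m}$, the expected mass of $\mathfrak m_{\bO}$ outside a suitable compact set is arbitrarily small. The general case follows.
\end{proof}

\subsection{The Contiguous Phase}

Suppose that $\Psi<0$ on $(0,1]$. Let $\chi_K(\eta)=\min\{1,(K-\|\eta\|_\infty)_+\}$, and define
\[
L_{N,K}\bydef\bm1\{\bY\text{ admissible},\,|T_N|\le K\}\;\E_{\bu}\big[L_N(\bY,\bu)\chi_K(\eta)\big]\le L_N.
\]
By a change of measure and Lemma~\ref{lem:tight},
\begin{equation}\label{eq:trunc}
\delta_K\bydef\limsup_N\E_{\QQ_N}(L_N-L_{N,K})\to0\qquad\text{as }K\to\infty.
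\end{equation}
Let $x_K=\E[\chi_K(\eta_\infty)e^{\mathcal Q(\eta_\infty)}]$. This is nondecreasing in $K$ and positive for large $K$. Lemmas~\ref{lem:expand} and~\ref{lem:post} give
\begin{align}
L_{N,K}&\le C_K\,e^{-\beta_N'}\,\ell^f_{\bD}(\bO)\,\bm1\{\bY\text{ admissible}\},\label{eq:up}\\
L_{N,K}&=\bm1\{|T_N|\le K\}\,e^{T_N-\beta_N'}\,(x_K+o_P(1))\qquad\text{under }\QQ_N.\label{eq:asym}
\end{align}

\paragraph{The sequence $\beta'_N$ is bounded.} Fix a large $K$. By \eqref{eq:trunc}, $\E_{\QQ_N}L_{N,K}\ge\frac12$ for large $N$. Since $\ell^f_{\bD}$ has Haar mean one, \eqref{eq:up} bounds $\beta_N'$ from above. On the other hand, $\E_{\QQ_N}L_{N,K}\le1$ and $T_N$ is tight, so \eqref{eq:asym} bounds $\beta_N'$ from below.

\paragraph{The likelihood ratio.} It follows that $e^{T_N-\beta_N'}$ and its inverse are tight under $\QQ_N$. Using $\E_{\QQ_N}L_{N,K}\le1$ in \eqref{eq:asym} once more shows that $x_\infty\bydef\lim_Kx_K$ is finite. Put $\beta_N=\beta_N'-\log x_\infty$. Letting $K\to\infty$ in \eqref{eq:trunc} and \eqref{eq:asym} gives $L_N=e^{T_N-\beta_N}+o_P(1)$. Thus $\log L_N=T_N-\beta_N+o_P(1)$ under $\QQ_N$.

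\paragraph{Contiguity.} Since $1/L_N$ is tight under $\QQ_N$, $\PP_N(E_N)\to0$ implies $\QQ_N(E_N)\to0$. Conversely, \eqref{eq:trunc}, \eqref{eq:up} and Proposition~\ref{prop:haar} give
\[
\PP_N(E_N)\le\delta_K+C_K\QQ_N(E_N)+o(1)
\]
for every $K$. This proves case 3 of Theorem~\ref{thm:threshold}. By contiguity, the expansion of $\log L_N$ also holds under $\PP_N$.

\paragraph{The optimal test.} The test $\{L_N>1\}$ minimizes the sum of errors. The excess error of $\{T_N>\beta_N\}$ is the $\QQ_N$-integral of $|L_N-1|$ over the event that the two tests differ. On that event, $|\log L_N|\le|\log L_N-T_N+\beta_N|$, and the right side is $o_P(1)$ under both laws. So the excess is at most $e^\delta-1+o(1)$ for every $\delta>0$. This proves Theorem~\ref{thm:LR}(1).

If the support is an interval, Fact~\ref{fact:lss}(2)--(3) show that $T_N-\E_{\QQ_N}T_N$ converges in law to $\mathcal N(0,\varsigma^2)$ under $\QQ_N$. By Le Cam's first lemma, every subsequential limit of $L_N$ has mean one. This forces $\beta_N-\E_{\QQ_N}T_N\to\varsigma^2/2$. Le Cam's third lemma gives the limit under $\PP_N$; see \cite[Chapter 6]{vdV}. The limiting sum of errors is $2\Pr(\mathsf Z>\varsigma/2)=\operatorname{erfc}(\varsigma/\sqrt8)$. This proves Theorem~\ref{thm:LR}(2).

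\subsection{Detection without Outliers}

Suppose that $\max\Psi>0$. Let $E_N$ be the event that $\bY$ is admissible and
\[
\ell^g_{\bD}(\bO)=(\det\varphi(\bY))^{1/2}\,\E_{\bu}(\bu^\UT\varphi(\bY)\bu)^{-N/2}>N.
\]
By Markov's inequality, $\QQ_N(E_N)\le1/N$.

The sequence $\beta_N'$ does not depend on the prior. It is therefore bounded, by the previous subsection applied to the Gaussian prior, for which $\Psi<0$ on $(0,1]$ by Lemma~\ref{lem:S}. Suppose that $\bY$ is admissible, $|T_N|\le K$ and $\|\eta\|_\infty\le K$. Then Lemmas~\ref{lem:expand} and~\ref{lem:sphere}(2) give $L_N(\bY,\bu)\le C_Kg_{\bD}(\bO^\UT\bu)$. Given $\delta>0$, Lemma~\ref{lem:tight} thus provides a $K$ such that, for large $N$,
\[
\PP_N(E_N^c)\le\delta+C_K\sup_{\bm\Lambda\text{ admissible}}\int\ell^g_{\bD}\,\bm1\{\ell^g_{\bD}\le N\}\,d\bO.
\]
The supremum tends to zero by Proposition~\ref{prop:rate}. This proves case 2 of Theorem~\ref{thm:threshold}. \qed

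\section{Proof of Proposition~\ref{prop:examples}}\label{app:examples}

We use the usual construction of a potential from its equilibrium measure. Let $X(z)=\prod_{j\le p}(z-a_j)(z-b_j)$, and take the branch with $\sqrt{X(z)}\sim z^p$ at infinity. Let $h$ be a real polynomial with positive leading coefficient. Suppose that $h$ has one simple zero in each gap and no other real zeros, and that $\int h\sqrt{|X|}=0$ over each gap. Scale $h$ so that $\mu=|h|\sqrt{|X|}/(2\pi)$ is a probability density on $\bigcup_j[a_j,b_j]$. Let $V'$ be the polynomial part of $h\sqrt X$. It has odd degree and positive leading coefficient.

The function $\frac12(V'-h\sqrt X)$ vanishes at infinity and has the same jump as $G$ across the support, so it equals $G$. The derivative of the effective potential is therefore zero on the support and $h\sqrt X$ off it. By the conditions on $h$, the effective potential is constant on the support and strictly larger elsewhere. So $\mu$ is the equilibrium measure of $V$, and Assumption~\ref{ass:main}(b)--(c) holds.

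\paragraph{Proof of Claim (1).} Take the support $[-2,-1]\cup[1,2]$ and $h\propto(\lambda-\lambda_0)(1+(\lambda-2)^2)^n$, with $\lambda_0\in(-1,1)$ fixed by the gap condition. The second factor is at most $2^n$ on $[1,2]$ and at least $10^n$ on $[-2,-1]$. Hence the right interval contributes $O(5^{-n})$ to the mass, to $G(1)$ and to $G(2)$. For $\lambda\in[-2,-1]$,
\[
\frac1{2-\lambda}\ge\frac14,\qquad\frac1{1-\lambda}-\frac1{2-\lambda}\ge\frac1{12}.
\]
So $G(1)>G(2)>0$ for large $n$. On the real line, $G$ is negative on $(-\infty,-2]$, decreases strictly from $G(-1)$ to $G(1)$ across the gap, and decreases strictly from $G(2)$ to $0$ on $[2,\infty)$. Put $\theta_1=1/G(-1)$, $\theta_2=1/G(1)$ and $\theta_3=1/G(2)$. Then $\theta$ is supercritical on $(\theta_1,\theta_2)\cup(\theta_3,\infty)$ and subcritical on $(0,\theta_1)\cup(\theta_2,\theta_3)$. The claim follows from Theorem~\ref{thm:threshold} and Corollary~\ref{cor:eig}.

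\paragraph{Proof of Claim (2).} Take the support $[-1,1]$ and $h\propto1+(2-\lambda^2)^{2n}$. As $n\to\infty$, the normalized $h$ tends to zero uniformly on $[-1,1]$ outside any neighborhood of the origin. So $\mu$ converges to the point mass at zero and $G(1)\to1$. Thus $\theta=1/2$ is subcritical for large $n$, and Corollary~\ref{cor:eig} gives contiguity of the eigenvalues.

By Lemma~\ref{lem:nu}, $\varphi(\lambda)\ge(\theta\pi\mu(\lambda))^2$. The variance of $\mu$ tends to zero, so its differential entropy tends to $-\infty$. Hence $\langle\log\varphi\rangle_\mu\to\infty$. Let $\mathsf H$ be the Shannon entropy of the prior. Then $\psi(s)\ge s/2-\mathsf H$, and Lemma~\ref{lem:S} gives
\[
\Psi(1)\ge\tfrac12\langle\log\varphi\rangle_\mu-\mathsf H>0
\]
for large $n$. Strong detection follows from Theorem~\ref{thm:threshold}. \qed

\end{document}
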